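# A sharp product inequality for $k$-fold sum and product sets of integers

Claude

*Autonomous unpublished manuscript*

## Section 1. Statement of the result and outline of the proof

For a finite set $A\subset\mathbb Z$, let $kA$ and $A^{(k)}$ be the sets of sums and of products of $k$ elements of $A$. Our aim is the following inequality.

**Theorem.** *For every integer $k\ge2$ and every $\varepsilon>0$ there is $N_0$ such that, if $A\subset\mathbb Z$ and $|A|=N\ge N_0$, then*
$$|kA|\cdot|A^{(k)}|>N^{k+1-\varepsilon}.\tag{1.1}$$
*In particular,*
$$\max\big(|kA|,|A^{(k)}|\big)>N^{\frac{k+1}2-\varepsilon}.\tag{1.2}$$

Arithmetic and geometric progressions show that the exponent $k+1$ in (1.1) is best possible.

Erdős and Szemerédi [E-S] conjectured (1.2) with exponent $k-\varepsilon$. We do not prove their conjecture, but we obtain its exponent to within a factor $2$ for every $k$.

Elekes, Nathanson and Ruzsa [E-N-R] proved (1.1) with exponent $3-2^{1-k}$. Building on [Ch], Bourgain and Chang [B-C] showed that the exponent in (1.2) tends to infinity, at the rate $(\log k)^{1/4}$. Pálvölgyi and Zhelezov [P-Z] improved the rate to $\log k/\log\log k$. For real numbers this rate cannot be exceeded, by the examples of Bloom, Sawin, Schildkraut and Zhelezov [B-S-S-Z]. Thus the Theorem is false in $\mathbb R$ for large $k$.

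For $k=2$ we obtain the exponent $3/2$. This should be compared with Solymosi's $4/3$ [So] and its later refinements, such as $135/101$ in [Z-W-Z].

We shall prove an entropy inequality. We write $H$, $I$ and $D$ for entropy, mutual information and relative entropy.

**Proposition 1.** *Let $\varepsilon>0$ and let $r$ be sufficiently large. Let $X,Z,Z'$ be independent random positive integers, each taking at most $e^r$ values. Then*
$$H(X)\le\big[H(X+Z)-H(Z)\big]+\big[H(XZ')-H(Z')\big]+\varepsilon r.\tag{1.3}$$

**Proposition 1 implies the Theorem.** Passing to the positive or the negative part of $A$, we may assume $A\subset\mathbb Z_{>0}$. Let $S_j$ be a sum of $j$ independent uniform elements of $A$. The increments $H(S_{j+1})-H(S_j)$ are non-increasing [K-V], so
$$H(S_k)-H(S_{k-1})\le\frac{\log|kA|-\log N}{k-1}.$$
The same holds for products. Apply (1.3) with $r=k\log N$ and with $\varepsilon/k^2$ in place of $\varepsilon$, taking for $Z,Z'$ a sum and a product of $k-1$ elements. ∎

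The proof of Proposition 1 is by contradiction and has three parts. In Section 2 we replace a counterexample by an extremal one, which satisfies three inequalities that we call *stability*. The first part then shows that a fixed proportion of the size of $X$ comes from $O(r)$ common divisors.

For a rational number $y$, write $y\equiv1\pmod\pi$ if $y-1\in\pi\mathbb Z_{(\pi)}$, where $\mathbb Z_{(\pi)}$ is the ring of fractions with denominator prime to $\pi$. An integer $\pi>1$ is a *site* of $X$, with constant $q$, if there are positive integers $x_0,x_1$ with $(x_0,\pi)=1$ and $\pi\mid x_1$ such that both events
$$\mathcal E_0=\{X/x_0\equiv1\bmod\pi\},\qquad \mathcal E_1=\{X/x_1\equiv1\bmod\pi\}$$
have probability at least $1/q$.

**Proposition 2.** *Suppose Proposition 1 fails. Then there are $\kappa>1$ and $q$ such that, for arbitrarily large $r$, the following exist: a $\kappa$-stable random positive integer $X$, numbers $\sigma_p\ge0$ indexed by the primes and almost all zero, and pairwise coprime sites $\pi_i$ with constant $q$, at most $qr$ in number. With $h=\sum_p\sigma_p\log p$, they satisfy*
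$$\max_x\mathbb P(X=x)\le e^{-r/q},\qquad \mathbb E\,v_p(X)^2\le q\sigma_p^2,\qquad \frac hq\le\sum_i\log\pi_i\le qh.\tag{1.4}$$

The second part shows that, at a site, the values of $X$ behave like convergent power series with arithmetic coefficients.

A *model* is a probability space $\mathcal T$ together with additive groups $F_j$ of bounded complex functions on $\mathcal T$, such that $F_0=\mathbb Z$, $F_iF_j\subset F_{i+j}$ and, for some $C$ and all $a\ge0$,
$$\int_{\mathcal T}\log|c|\ge-Cj\quad(0\ne c\in F_j),\qquad \#\{c\in F_j:\sup|c|\le e^a\}\le e^{(j+a+2)^C}.\tag{1.5}$$
The simplest example is a point with $F_j=n^{-j}\mathbb Z$. Put
$$v_\pi(y)=\frac1{\log\pi}\sum_{p\mid\pi}v_p(y)\log p.$$

A *chart of order $J$* at $\pi$, with constant $q$, consists of a set $\mathcal E$ of integers prime to $\pi$ with $\mathbb P(X\in\mathcal E)\ge1/q$, and polynomials
$$\varphi(x)=1+\sum_{j=1}^Jc_j(x)s^j,\qquad c_j(x)\in F_j,\quad\sup|c_j(x)|\le10^{-j}\qquad(x\in\mathcal E).$$
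We require the following for every homogeneous $g\in\mathbb Z[y_1,\dots,y_J]$ with degree and coefficients bounded by $J$, and every $\mathbf x\in\mathcal E^J$:
$$g(\mathbf x)=0\ \Longrightarrow\ \operatorname{ord}_sg(\varphi(\mathbf x))>J,\tag{1.6}$$
$$\min\big(J,\operatorname{ord}_sg(\varphi(\mathbf x))\big)\le q\,v_\pi(g(\mathbf x)).\tag{1.7}$$

**Proposition 3.** *In the situation of Proposition 2 there are a model and a constant $q'$ with the following property. For every $J$ there are arbitrarily large $r$ for which the sites having a chart of order $J$ with constant $q'$ satisfy $\sum\log\pi_i\ge h/q'$.*

The third part shows that this cannot happen.

**Proposition 4.** *Given a model and $q$, there are $J$ and $r_0$ such that the following is impossible for $r\ge r_0$: a random positive integer $X$ and at most $qr$ pairwise coprime integers $\pi_i$ satisfy (1.4), and every $\pi_i$ has a chart of order $J$ with constant $q$.*

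Propositions 2, 3 and 4 together prove Proposition 1.

Several of the tools come from elsewhere. The use of an extremal entropy functional follows Gowers, Green, Manners and Tao [G-G-M-T], and Lemma 2.4 is modelled on Cohen and Zakharov [C-Z]. Conditioning on a weak Gaussian observation, or on random coordinates, is familiar from [El] and [R-T]. Section 4 uses Kuranishi's construction from deformation theory. Section 5 is a counting substitute for the Hodge index theorem on an arithmetic surface. It was suggested by combining that theorem with the bound on second eigenvalue multiplicity in [J-T-Y-Z-Z], although neither result is used.

Throughout, $c$ and $C$ denote positive constants independent of $r$, which may change from line to line.

## Section 2. Reduction to stable variables and preliminary estimates

We treat $(\mathbb Q,+)$ and $(\mathbb Q_{>0},\times)$ together and write both additively.

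Let $X$ be a finitely supported positive rational variable with law $\mu$. We call it *$\kappa$-stable* if, for each of the two groups, there is an independent finitely supported $Z$ with law $\lambda$ such that
$$\kappa D(\nu*\lambda\|\mu*\lambda)\le D(\nu\|\mu),\tag{S1}$$
$$\kappa D(\mu*\zeta\|\mu*\lambda)\le D(\zeta\|\lambda),\tag{S2}$$
$$(\kappa-1)I(W;Z)\le D(\nu\|\mu)+I_\nu(W;Z\mid X+Z).\tag{S3}$$
Here $\nu\ll\mu$ and $\zeta\ll\lambda$ are arbitrary, and $W$ is any function of $Z$ and of independent randomness. The subscript $\nu$ means that $X$ is given the law $\nu$.

Suppose (1.3) fails, with $\varepsilon<1$. Put $\alpha=\varepsilon/8$ and $K=1+\alpha$, and define
$$\Phi(\mu,\lambda,\lambda')=H(X)-\sum\Big(K\big[H(X+Z)-H(Z)\big]+\alpha H(Z)\Big),$$
where the sum is over the two groups. Maximize $\Phi$ over all laws on the three given supports. The maximum is at least $\varepsilon r/2$.

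**Lemma 2.1.** *The maximizing $X$ is $\kappa$-stable for some $\kappa=\kappa(\varepsilon)>1$, and its atoms are at most $e^{-\varepsilon r/2}$.*

**Proof.** Entropy differs from its linearization at $\mu$ by $-D(\cdot\|\mu)$. The linear part of $\Phi$ vanishes on the simplex of laws $\nu\ll\mu$, because $\mu$ is an interior maximum there. Hence
$$\Phi(\nu,\lambda,\lambda')=\Phi(\mu,\lambda,\lambda')-D(\nu\|\mu)+K\sum D(\nu*\lambda\|\mu*\lambda).\tag{2.1}$$
This gives (S1). Varying $\lambda$ gives (S2), with constant $K/(K-\alpha)$. If $\nu$ is a point mass, the left side of (2.1) is at most $0$, which bounds the atoms.

Finally, condition $Z$ on $W$ and average. This changes $\Phi(\nu,\lambda,\lambda')$ by
$$KI_\nu(W;X+Z)-(K-\alpha)I(W;Z)=\alpha I(W;Z)-KI_\nu(W;Z\mid X+Z).$$
By maximality and (2.1), the change is at most $D(\nu\|\mu)$. This is (S3). ∎

**Lemma 2.2.** *Let $X$ be stable and let $f$ be a homomorphism on either group. Let $\xi=0$ or, if the target is Euclidean, let $\xi$ be an independent centred Gaussian. Then*
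$$I(X;f(X)+\xi)\le C\big(D(\nu\|\mu)+I_\nu(X;f(X)+\xi)\big).\tag{2.2}$$
*If $f(X)$ is constant on an event of probability $\delta$, then*
$$H(f(X))+H(f(Z))\le C\log(1/\delta).\tag{2.3}$$
*If $f(X)$ is not constant, it takes no value with probability greater than $1-c$.*

**Proof.** Put $U=f(X)+\xi$ and $W=f(Z)-\xi$. Given $X+Z$, the pairs $(U,X)$ and $(W,Z)$ determine each other. Averaging (S1) over the laws of $X$ given $U$ shows that $\kappa I(U;X+Z)\le I(U;X)$. Therefore
$$(1-\kappa^{-1})I(U;X)\le I(U;X\mid X+Z)\le I(W;Z).$$
Also $I_\nu(W;Z\mid X+Z)\le I_\nu(U;X)$. Now (S3) gives (2.2) and (2.3).

For the last assertion, an atom of mass $1-\delta$ forces $H(f(X))\ge\delta\log(1/\delta)$. This contradicts (2.3) when $\delta>0$ is small. ∎

By the variational formula for $D$, (S1) implies, for bounded $F$,
$$\log\mathbb E\exp\big(\kappa\,\mathbb E[F(X+Z)\mid X]\big)\le\kappa\log\mathbb E\,e^{F(X+Z)}.\tag{2.4}$$
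Expanding to second order, we see that

$$\text{functions of }X\text{ and of }X+Z\text{ have correlation at most }\kappa^{-1/2}.\tag{2.5}$$

By (S2), the same holds with $X$ and $Z$ interchanged.

**Lemma 2.3.** *If $\theta$ is a real homomorphism, then $\theta(X)$ and $\theta(Z)$ have comparable variances. Each of them, centred and normalized to variance $1$, satisfies $\mathbb Ee^{c|\cdot|}\le C$.*

**Proof.** The first assertion follows from (2.5). Centre both variables, put $\|y\|=\min(|y|,R)$, and let
$$\psi(t)=\log\mathbb Ee^{t\|\theta(X)\|}+\log\mathbb Ee^{t\|\theta(Z)\|},\qquad m=\mathbb E\|\theta(X)\|+\mathbb E\|\theta(Z)\|.$$
Apply (2.4) and its analogue to $F=t\|\theta\|$. The triangle inequality and $tm\le\psi(t)$ give $\psi(\kappa t)\le4\kappa\psi(t)$.

Choose $t$ with $\psi(t)=1$. Then $\psi(3t)\le C$. Since $e^y-1\le ye^y$, Cauchy–Schwarz gives $tm\ge c$. Thus $\psi(c/m)\le1$. Let $R\to\infty$. ∎

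**Lemma 2.4.** *For the maximizer of Lemma 2.1, the group $\Gamma$ generated by the ratios of values of $X$ has rank at most $Cr$.*

We use two results from [G-G-M-T]. For variables in $\mathbb F_2^n$, let $d[U;U']=H(U+U')-\frac12H(U)-\frac12H(U')$, computed with independent copies.

- (Theorem 1.8 there.) Some subspace $V$ satisfies $d[U;\mathrm{unif}(V)]\le11d[U;U']$. Consequently $H(U\bmod V)\le22d[U;U']$ and $\log|V|\le H(U)+22d[U;U']$.
- (Lemma A.2 there.) For any coupling with $R=U+U'$, the average of $d[(U|R);(U'|R)]$ over the values of $R$ is at most $3I(U;U')+2H(R)-H(U)-H(U')$.

**Proof.** We work in the multiplicative group, still written additively. By (S3) with $\nu=\mu$, the variable $Z$ lies in one coset of $\Gamma$. So we may translate $X$ and $Z$ into $\Gamma$.

Let $f$ map $\Gamma$ onto a nonzero $\mathbb F_2$-space, and put $Y=f(X+Z)$. By (S1) and (S3),
$$H(f(X)\mid Y)\ge cH(f(X))\ge c'H(Y)>0.\tag{2.6}$$
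Let $S_n$ be a sum of $n$ independent copies of $Y$. We claim that, for a constant $n$, some subspace $V$ satisfies
$$H(S_n)-H(S_n\bmod V)>c\dim V.\tag{2.7}$$
Starting from $\Gamma/2\Gamma$ and passing repeatedly to the quotient by $V$, we then get $\dim\Gamma/2\Gamma\le CH(S_n)\le Cr$.

To prove the claim, consider variables $U$ equipped with a conditioning variable $\omega$. Let $(U_i,\omega_i)$ be independent copies. Put
$$e=H(U\mid\omega),\qquad s=H(U_1\mid U_1+U_2,\omega_1,\omega_2),\qquad\rho=s/e\le1.$$
Define two children:
$$U^+=(U_1+U_2\mid\omega_1,\omega_2),\qquad U^-=(U_1\mid U_1+U_2,\omega_1,\omega_2).$$
Write $U'=U_1+U_2$, $U''=U_1+U_3$ and $\omega'=(U_1+\dots+U_4,\omega_1,\dots,\omega_4)$. The chain rule gives
$$e^++e^-=2e,\qquad e^-=s\le s^+,\qquad s^++s^-=2s+\iota,\qquad\iota=I(U';U''\mid\omega').$$

Start from $Y$, for which $\rho\ge c$ by (2.6). Fix a small $\delta$. Whenever one of $U^\pm$, $U^{+\pm}$ has ratio greater than $\rho+\delta$, move to it. We stop after at most $1/\delta$ moves. The identities then give $\iota\le2\delta e$ and $s^+\ge(\rho-\delta)e^+$. Applying them to $U^+$ gives
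$$s^{+-}\ge\rho e^{+-}-4\delta e^+\ge(\rho^2-8\delta)e.\tag{2.8}$$
Note that $U^{+-}=(U'\mid\omega')$.

Put $R=U'+U''$. The variables $U',U'',R$ play symmetric roles given $\omega'$. The two quoted results therefore provide subspaces $V=V(\omega',R)$ with
$$H(U'\bmod V\mid\omega',R)\le66\iota,\qquad\mathbb E\dim V\le Ce.$$
Take two independent copies of this whole construction. Conditioning on $R_2$ loses at most $\iota$, so
$$s^{+-}=H(U_1'\mid U_1'+U_2',\omega_1',\omega_2')\le67\iota+\mathbb E_{V_2}H(U_1'\mid U_1'\bmod V_2).$$
By (2.8), some $V$ has $H(U'\mid U'\bmod V)>c\dim V$. Since $U'$ is distributed as a sum of boundedly many copies of $Y$, (2.7) follows. ∎

## Section 3. Proof of Proposition 1, Part I: The common divisors

We prove Proposition 2 in five steps. Let $\mu$ be the maximizer of Lemma 2.1. Put
$$\sigma_p^2=\operatorname{Var}_\mu v_p(X),\qquad h=\sum\sigma_p\log p,\qquad w_p=\frac{\sigma_p\log p}h.$$
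Thus $w$ is a probability measure on the primes.

Let $\operatorname{ht}(y)=\sum_p|v_p(y)|\log p$. The ratio of two independent values of $X$ has expected height at most $\sqrt2h$. Since the atoms are at most $e^{-cr}$, we have $h\ge cr$.

Fix a value $x_*$ of $X$, and let $\bar x$ be the image of $x/x_*$ in $\Gamma\otimes\mathbb R$. This space has dimension $d\le Cr$. Give it the Euclidean structure in which $\operatorname{Cov}_\mu\bar X$ is the identity. For $\sigma_p>0$, the functional $v_p/\sigma_p$ is then a unit vector $\theta_p$.

**Step 1.** *There is $\delta>0$ such that, for large $r$, $D(\nu\|\mu)\le\delta r$ implies $\sum_pw_p\operatorname{Var}_\nu\langle\theta_p,\bar X\rangle\ge\delta$.*

Suppose this fails along a sequence with $\delta\to0$ and $r\to\infty$. Let $\Pi$ be the spectral projection of $\operatorname{Cov}_\nu\bar X$ for the interval $[0,\sqrt\delta]$. Then $\sum w_p|\theta_p-\Pi\theta_p|^2\le\sqrt\delta$.

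Let $W=\Pi\bar X+\delta^{1/8}\xi$, with $\xi$ standard Gaussian. We have $I_\nu(X;W)\le\delta^{1/4}d$. By (2.2), under the law $\mu$,
$$I(X;W)=o(r),\qquad\sum_pw_p\,\mathbb E\operatorname{Var}\big(\langle\theta_p,\bar X\rangle\mid W\big)=o(1).\tag{3.1}$$

Let $(X^*,W^*)$ be an independent copy of $(X,W)$, and let $X^\circ$ be a conditionally independent copy of $X^*$ given $W^*$. Put $b_p=\lceil v_p(X^*)-\eta\sigma_p\rceil$, where $\eta\to0$ slowly. By (3.1), the set of $p$ with $v_p(X^\circ)<b_p$ has expected $w$-measure $o(1)$.

Sample a list $T$ of $\lceil Lr\rceil$ primes independently from $w$, where $L\to\infty$ slowly. Let $T'$ be the sublist on which $v_p(X^\circ)\ge b_p$. It typically omits $o(r)$ entries, and its entropy given $T$ is $o(r)$. Hence the law of $X^\circ$ given $(X^*,W^*,T,T')$ typically has divergence $o(r)$ from $\mu$.

Fix such data. The additive homomorphism
$$f(x)=\big(x\bmod p^{b_p}\mathbb Z_{(p)}\big)_{p\in T'}$$
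vanishes under this conditional law. So $H(f(X))=o(r)$ by (2.2).

Let $X,\tilde X$ be conditionally independent copies given $(W,f(X))$. Their mutual information is $o(r)$ and the atoms of $\mu$ are at most $e^{-cr}$. Hence $X\ne\tilde X$ with probability $1-o(1)$. By (3.1), $\operatorname{ht}(\tilde X/X)=o(h)$ in probability.

We have $v_p(X-\tilde X)\ge b_p$ for $p\in T'$. Hoeffding's inequality, with a union bound over the at most $e^{2r}$ pairs of values, shows that for typical $T$ this extends to a set of primes of $w$-measure $1-o(1)$. The numerator of $1-\tilde X/X$ is nonzero and at most $e^{o(h)}$. Consequently
$$\sum_pw_p\,\mathbb E\min\big(1,\langle\theta_p,\bar X^*-\bar X\rangle_+\big)=o(1).$$
But $X$ and $X^*$ are independent, so each expectation is at least $c$ by Lemma 2.3. This is a contradiction.

**Step 2.** *A second maximization.*

Let $Y=\sqrt\beta\,\bar X+\xi$, where $\xi$ is standard Gaussian and $\beta$ is a small constant. Maximize
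$$\Phi(\mu',\lambda,\lambda')-\tfrac\alpha2D(\mu'\|\mu)-K\,I_{\mu'}(X;Y)$$
over $\mu'\ll\mu$ and $\lambda,\lambda'$. Since $I_\mu(X;Y)\le\beta d/2$ and $\mu$ maximized $\Phi$, the maximizer has $D(\mu'\|\mu)\le K\beta d/\alpha$. Fix $\beta$ so small that Step 1 applies to $\mu'$ and the new maximum is at least $\varepsilon r/4$.

Identity (2.1) holds for the new functional with two changes. The coefficient of $D(\nu\|\mu')$ is $1+\alpha/2<K$, and there is a third term for the channel $X\mapsto Y$. So $\mu'$ is stable, its atoms are at most $e^{-cr}$, and (2.5) also holds with $Y$ in place of $X+Z$. Applying the last fact to linear functions gives
$$\operatorname{Cov}\bar X\le C\cdot\mathrm{Id},\qquad\mathbb E\operatorname{Cov}(\bar X\mid Y)\ge c\operatorname{Cov}\bar X.\tag{3.2}$$

From now on $X$ has law $\mu'$. Divide its values by their greatest common divisor, which preserves stability. Put $g_p=v_p(X)/\sigma_p\ge0$. Lemma 2.2 applied to $X\bmod p$ gives $\mathbb P(g_p=0)\ge c$. With (3.2) and Lemma 2.3, this yields $\mathbb Eg_p^4\le C$.

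By Step 1, the primes with $\operatorname{Var}g_p\ge c$ have $w$-measure at least $c$. Call them *live*.

**Step 3.** *The live primes can be partitioned into at most $Cr$ classes such that any $n$ primes in one class satisfy $\operatorname{Var}(g_{p_1}+\dots+g_{p_n})\ge cn^2$.*

Let $M(y)=\mathbb E[\bar X\mid Y=y]-\mathbb E\bar X$. This is a gradient, so $T_j=\mathbb E\nabla^jM(Y)$ is a symmetric tensor of order $j+1$. Bessel's inequality for Hermite polynomials and (3.2) give
$$\|T_j(\theta,\cdot)\|_{HS}^2\le Cj!\,|\theta|^2.\tag{3.3}$$
We have $T_1=\sqrt\beta\,\mathbb E\operatorname{Cov}(\bar X\mid Y)$. For live $p$, the vector $b_p=T_1\theta_p$ therefore satisfies $c\le|b_p|\le C$.

Since $g_p\ge0$, we have $\langle\theta_p,M(y)\rangle\ge-C$ for all $y$. Expand $\mathbb E\langle\theta_p,M(Y-Lb_p)\rangle$ in powers of $L$. For a large constant $L$ we obtain
$$\sum_{j\ge2}\frac{(-L)^j}{j!}\big\langle T_j,\theta_p\otimes b_p^{\otimes j}\big\rangle\ge L|b_p|^2-C\ge1.\tag{3.4}$$

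Suppose $n$ live primes satisfy $|\langle b_p,b_{p'}\rangle|\le\tau$ for $p\ne p'$. Let $S$ be the average of $\theta_p\otimes\theta_p+b_p\otimes b_p$ over them, so that $\operatorname{tr}S\le C$. Negative powers of $S$ are taken on its range.

By (3.3), symmetry and the inequality $\sqrt{st}\le(s+t)/2$,
$$\|(S^{1/4}\otimes S^{1/4}\otimes\mathrm{Id})T_j\|_{HS}^2\le Cj!.$$
Apply $S^{-1/4}$ in the first two places to the average of $\theta_p\otimes b_p^{\otimes j}$. The result has squared norm
$$\frac1{n^2}\sum_{p,p'}\langle\theta_p,S^{-1/2}\theta_{p'}\rangle\langle b_p,S^{-1/2}b_{p'}\rangle\langle b_p,b_{p'}\rangle^{j-1}\le C^j\Big(\tau+\frac dn\Big).$$
For $p\ne p'$ we used that each of the first two factors has mean square at most $\operatorname{tr}S$. For $p=p'$ we used $\langle\theta,S^{-1/2}\theta\rangle^2\le|\theta|^2\langle\theta,S^{-1}\theta\rangle$, and the same for $b$.

Averaging (3.4) and using Cauchy–Schwarz gives $1\le C(\tau+d/n)^{1/2}$. For a small constant $\tau$, this forces $n\le Cd$.

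Take a maximal family of this kind. Every live $p$ has $|\langle b_p,b_{p'}\rangle|>\tau$ for some member $p'$. Classify $p$ by $p'$ and the sign. Within a class $|\sum b_{p_i}|\ge cn$, while $|T_1\theta|^2\le C\operatorname{Var}\langle\theta,\bar X\rangle$ for all $\theta$. This proves Step 3.

**Step 4.** *For each $\delta>0$, the functions $g_p$ in one class are covered by $C(\delta)$ balls of radius $\delta$ in $L^2$.*

Otherwise there are arbitrarily long $\delta$-separated sequences, each inside one class. Consider the triples $(g_p,1_{g_p=0},\langle\theta_p,\xi\rangle)$ along them. By Ramsey's theorem and tightness, we may pass to a limit in distribution which is an infinite spreadable sequence $(g_i,\chi_i,\xi_i)$. By the theorem of de Finetti and Ryll-Nardzewski, it is conditionally i.i.d.

Let $U$ be the directing measure of $(g_i)$, let $e$ be its mean, and let $U_0$ be $U$ translated to mean zero. The sequence $(\xi_i)$ is exchangeable, Gaussian and independent of $(g_i)$. So $U_0$ can be recovered by deconvolution from the sequence $\sqrt\beta g_i+\xi_i$.

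The correlation bound between $X$ and $Y$ passes to the limit. Since $U_0$ is determined by both sequences, it is deterministic. Thus $g_i=e+\epsilon_i$, where the $\epsilon_i$ are i.i.d. and independent of $e$. Separation gives $\operatorname{Var}\epsilon_i>0$, and Step 3 gives $\operatorname{Var}e>0$.

Since $g_i\ge0$ and $e$ is not constant, there is $c'>0$ such that all $g_i>c'$ with probability greater than $c'$. Fix $n$. At late stages of the approximation, $p_1\cdots p_n\mid X$ with probability at least $c'$. By (2.3), $H(X\bmod p_1\cdots p_n)$ is then bounded independently of $n$. Hence so is $H(\chi_1,\dots,\chi_n)$.

An exchangeable sequence of bounded entropy has all its terms equal. Therefore all $g_i$ vanish with positive probability, which contradicts $\operatorname{Var}\epsilon_i>0$.

**Step 5.** *Each ball yields a site.*

Choose $c_1$ so that $\mathbb P(g_p\ge2c_1)\ge c_1$ for all live $p$. Partition the live primes using the balls of Step 4. Let $P$ be one part, fix $p'\in P$, and let $\mathcal E=\{g_{p'}\ge2c_1\}$.

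Put $a_p=\lceil c_1\sigma_p\rceil$. For $p\in P$, the part of $\mathcal E$ on which $p^{a_p}\nmid X$ has probability at most $C\delta^2$.

Impose the conditions $p^{a_p}\mid X$ one at a time. Suppose that at some point half of $\mathcal E$ has been lost, and stop at the first such point. Let $\pi$ be the product of the moduli used. Then $\mathbb P(\pi\mid X)\ge c_1/4$, so $H(X\bmod\pi)\le C$. But $X\bmod\pi$ determines the first condition that fails, so its entropy is at least $c\log(1/\delta)-C$. For a small constant $\delta$ this is impossible.

Hence the full product $\pi=\prod_{p\in P}p^{a_p}$ divides $X$ with probability at least $c_1/2$, and $H(X\bmod\pi)\le C$.

Each $p$ fails to divide $X$ with probability at least $c$. So some residue class modulo $\pi$, of probability at least $c$, is prime to a subproduct $\pi'$ with $\log\pi'\ge c\log\pi$. This gives $\mathcal E_0$ for $\pi'$.

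The class of $X$ in $\mathbb Q^\times/(1+\pi'\mathbb Z_{(\pi')})$ is constant on $\mathcal E_0$. By the multiplicative case of (2.3), it has bounded entropy. So it takes a value of probability at least $c$ on which $\pi'\mid X$. This gives $\mathcal E_1$.

We have found at most $Cr$ coprime sites with $\sum\log\pi_i\ge ch$. Also $\sum\log\pi_i\le C\,\mathbb E\log X\le Ch$. This proves Proposition 2. ∎

## Section 4. Proof of Proposition 1, Part II: The local expansions

We prove Proposition 3. Take an ultraproduct of the examples of Proposition 2 with $r\to\infty$, and use Loeb measures. Until Step 5, fix one site $\pi$ of the ultraproduct with $\pi$ infinite. Put $\Omega=\mathcal E_0\sqcup\mathcal E_1$.

**Step 1.** *Affine maps.*

Let $f(X)$ be a measurable function with values in a countable abelian group or in $\mathbb C^n$. Call it *affine*, for one of our two groups, if there are measurable $f',f''$ such that
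$$f(X)+f'(Z)=f''(X+Z)\quad\text{almost surely.}$$
We need three facts.

**(a)** *An affine map that is constant on an event of probability $\delta>0$ is countably valued, and $H(f(X))+H(f'(Z))\le C\log(1/\delta)$.*

Apply the proof of (2.3) to finite-valued functions of $f'(Z)$ and of $f(X)$. These agree almost surely with internal functions.

**(b)** *The values of a countably valued affine map generate a finitely generated group.*

Divide by the group generated by finitely many values carrying nearly all the mass. By (a), as in the last part of Lemma 2.2, the resulting map is zero.

**(c)** *The complex affine functions form a closed subspace of $L^2$, and $\|f\|_{2j}\le Cj\|f\|_2$ on it. For an event $\mathcal E$ of positive probability, restriction from this subspace to $L^2(\mathcal E)$ has finite-dimensional kernel and closed range.*

Inequalities (2.4) and (2.5) pass to Loeb measure, so the proof of Lemma 2.3 applies. In it $m$ stays bounded as $R\to\infty$, because $\psi(c/m)\le1$ gives uniform integrability. The first sentence of (c) follows.

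If the second fails, then for every $n$ there are centred orthonormal real affine functions $f_1,\dots,f_n$ whose variances on $\mathcal E$ are as small as we wish. Let $W$ be the cell of $(f_i'(Z))_{i\le n}$ in a randomly shifted grid of mesh $1/n$, with all cells beyond distance $n$ from the origin merged. On $\mathcal E$, the variable $X+Z$ determines $W$ with probability as close to $1$ as we wish. By (S3), $H(W)$ is bounded independently of $n$.

Hence, outside a set of probability $\delta$, the vector $(f'_i(Z))$ is within distance $1$ of a subspace of dimension $C(\delta)$. Its component orthogonal to this subspace has second moment at least $c(n-C(\delta))$ and fourth moment at most $Cn^2$. This is impossible for small $\delta$ and large $n$.

**Step 2.** *A universal ring.*

Call a map from $\Omega$ to an abelian group *additive* if there is a countably valued affine map for $(\mathbb Q,+)$, with values in some larger group, which agrees with it up to a constant on each of $\mathcal E_0,\mathcal E_1$. Define *multiplicative* in the same way.

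A *solution of order $j$* consists of a commutative ring $R$, an ideal $\mathfrak n$ with $\mathfrak n^j=0$, an element $t\in\mathfrak n$, and a multiplicative map $f:\Omega\to1+\mathfrak n$ such that
$$a=f\,1_{\mathcal E_0}+tf\,1_{\mathcal E_1}\tag{4.1}$$
is additive. Quotients and finite products of solutions are solutions.

The entropy of a solution is bounded in terms of $j$. Indeed, suppose $f\bmod\mathfrak n^i$ has bounded entropy. Then $a\bmod\mathfrak n^{i+1}$ is constant on a subset of $\mathcal E_1$ of measure bounded below, so it has bounded entropy by (a). Hence $f\bmod\mathfrak n^{i+1}$ is constant on a subset of $\mathcal E_0$ of measure bounded below, and it too has bounded entropy by (a).

The bound applies to any finite number of solutions jointly, together with their affine maps. So all solutions of order $j$ are measurable with respect to fixed countable partitions, and their product is again a solution. Let $R_j$ be the subring of the product generated by $t$ and the values of $f$. It is universal among solutions of order $j$, and $R_{j+1}/\mathfrak n^j=R_j$.

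By (b), the ideal $\mathfrak n\subset R_2$ is a finitely generated group. It follows that
$$\mathcal O=\varprojlim R_j=\mathbb Z[[t_1,\dots,t_e]]/\mathcal I,$$
where each $t_i$ is $t$ or a value of $f-1$. For almost every $x\in\Omega$ we obtain an element $f(x)\in\mathcal O$.

There is an actual solution of order $j$ in ${}^*\mathbb Z/\pi^j$. It has $t=x_1/x_0$, and $f(x)=x/x_i$ on $\mathcal E_i$. It is countably valued by the same induction, using (2.3). So we have compatible homomorphisms
$$\mathcal O\to{}^*\mathbb Z/\pi^j,\qquad f(x)\mapsto x/x_0\quad\text{for almost every }x\in\mathcal E_0.\tag{4.2}$$

**Step 3.** *The ideal $\mathcal I\,\mathbb C[[t_1,\dots,t_e]]$ is generated by convergent series. Modulo this ideal, almost every $f(x)$ is represented by a convergent series.*

Let $\mathcal H_+,\mathcal H_\times\subset L^2(\Omega)$ be spanned by $1_{\mathcal E_0}$ and the restrictions of the complex affine functions for the respective groups. These spaces are closed by (c). Consider
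$$\mathcal F(t,a,\ell)=a-e^\ell1_{\mathcal E_0}-te^\ell1_{\mathcal E_1}$$
as a map from $\mathbb C\times\mathcal H_+\times\mathcal H_\times$ to $L^2(\Omega)$. By the moment bound in (c), it is holomorphic near $(0,1_{\mathcal E_0},0)$.

Its derivative there is $\dot a-\dot t$ on $\mathcal E_1$ and $\dot a-\dot\ell$ on $\mathcal E_0$. Apply (c) first to $\dot a$ on $\mathcal E_1$ and then to $\dot\ell$ on $\mathcal E_0$. We see that the derivative has finite-dimensional kernel and closed range.

Project $\mathcal F$ onto this range. By the implicit function theorem, the zero set of the projection is a finite-dimensional manifold. The remaining components of $\mathcal F$ cut out an analytic germ in it, possibly non-reduced. Let $\mathcal A$ be its local ring.

Let $R$ be a finite local $\mathbb C$-algebra. The $R$-points of the germ are exactly the solutions in $R$, with $f=e^\ell$. In one direction, the induction of Step 2 shows that an $R$-point is countably valued. In the other, $R$ and $1+\mathfrak n$ are divisible, so any larger groups retract onto them. Therefore
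$$\hat{\mathcal A}=\mathbb C[[t_1,\dots,t_e]]/(\mathcal I).$$
On the manifold, $e^\ell$ is a convergent series with coefficients in $L^2(\Omega)$. Hence $f(x)\in\mathcal A$ for almost every $x$. We may take the $t_i$ from $t$ and such values. Then $\mathbb C\{t_1,\dots,t_e\}\to\mathcal A$ is onto, which proves Step 3.

Let $\mathcal G\subset\mathcal E_0$ be a subset of full measure on which this convergence and (4.2) hold. Enlarge $\mathcal I$ by all $g(f(\mathbf x))$ such that $g$ is a homogeneous integer polynomial, $\mathbf x$ is a tuple from $\mathcal G$, and $g(\mathbf x)=0$. Both (4.2) and Step 3 remain true.

**Step 4.** *There are a finitely generated field $\mathbb K$ and a local homomorphism $\varphi:\mathbb Q[[t_1,\dots,t_e]]/(\mathcal I)\to\mathbb K[[s]]$ such that, writing $\varphi(x)$ for $\varphi(f(x))$,*
$$\operatorname{ord}_sg(\varphi(\mathbf x))\le C\operatorname{st}v_\pi(g(\mathbf x))\tag{4.3}$$
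*for all homogeneous integer polynomials $g$ and all tuples $\mathbf x$ from $\mathcal G$.*

Here the constant may depend on the site. Write $\pi=\prod p^{a_p}$ and give $p$ the weight $a_p\log p/\log\pi$. For almost every $p$, the number $p^{a_p}$ is infinite. The real valuation $v=\operatorname{st}(v_p/a_p)$ is then trivial on $\mathbb Q$.

By (4.2), $v$ induces a valuation on $\mathbb Q[[t_1,\dots,t_e]]$ with $v(t_i)\ge1$ and $v=\infty$ on $\mathcal I$. It is infinite on one of the finitely many minimal primes over $(\mathcal I)$. Fix a minimal prime $\mathfrak p$ that occurs for a set of $p$ of positive outer measure. Let
$$B=\mathbb Q[[t_1,\dots,t_e]]/\mathfrak p,\qquad d=\dim B.$$
If $d=0$, take $\varphi:B=\mathbb Q\to\mathbb Q[[s]]$.

Otherwise, after adjoining integer linear combinations to the generators, assume that $t_1,\dots,t_d$ is a system of parameters of $B$. Then $B$ is finite over $\mathbb Q[[t_1,\dots,t_d]]$. By Puiseux's theorem there are $n$, a finite extension $\mathbb K$ of $\mathbb Q(\tau_1,\dots,\tau_d)$, and an embedding
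$$\varphi:B\to\mathbb K[[s]],\qquad\varphi(t_i)=\tau_is^n\quad(i\le d).$$
The valuation $\operatorname{ord}_s\circ\,\varphi$ is divisorial, since it extends a multiple of the order function on $\mathbb Q[[t_1,\dots,t_d]]$.

The Izumi–Rees theorem [Re] says that, on a complete Noetherian local domain, a divisorial valuation centred at the maximal ideal $\mathfrak m$ is at most a constant times the $\mathfrak m$-adic order. Thus $\operatorname{ord}_s\varphi(b)\le Cv(b)$ for each of the chosen primes. Averaging over $p$ gives (4.3).

**Step 5.** *The model.*

We first control the series $y=(\varphi(t_{d+1}),\dots,\varphi(t_e))$. Let $\mathcal R=\mathbb Z[[t_1,\dots,t_e]]$. We claim that $\mathfrak p\cap\mathcal R$ contains $e-d$ elements whose Jacobian determinant in $t_{d+1},\dots,t_e$ is not in $\mathfrak p$.

If not, Cramer's rule gives a derivation $\partial=\sum_{i>d}A_i\,\partial/\partial t_i$ which preserves $\mathfrak p\cap\mathcal R$, where the $A_i\in\mathcal R$ are not all in $\mathfrak p$. Since $\mathcal I\subset\mathcal R$, the prime $\mathfrak p$ is minimal over the ideal generated by $\mathfrak p\cap\mathcal R$. In characteristic zero, the minimal primes over a $\partial$-stable ideal are $\partial$-stable. So $\partial$ induces a nonzero derivation of $B$ over $\mathbb Q[[t_1,\dots,t_d]]$, which contradicts separability.

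Let $l$ be the order in $s$ of this Jacobian at $y$. Write $y=y_0+s^{l+1}z$, where $y_0$ is the truncation at degree $2l+1$. Multiply the equations by the adjugate of the Jacobian matrix at $y_0$ and divide by $s^{2l+1}$. They take the form
$$z=sG(s,z).\tag{4.4}$$
The coefficient of $s^j$ in $G$ is an integer polynomial of degree $O(j+1)$ in $z$ and finitely many elements of $\mathbb K$. Solving recursively, we find a finite set $E\subset\mathbb K$ such that the coefficient of $s^j$ in each $\varphi(t_i)$ lies in
$$E_j=\text{the }\mathbb Z\text{-span of the products of at most }j\text{ elements of }E.$$
Since $f(x)\in\mathcal O$, the same holds for $\varphi(x)$.

Now repeat the argument with $\mathcal R=\mathbb C\{t_1,\dots,t_e\}$, once for each field factor $\mathbb L$ of $\mathbb K\otimes_{\mathbb Q(\tau)}\mathbb C(\tau)$. The kernel of $\mathbb C[[t_1,\dots,t_e]]\to\mathbb L[[s]]$ lies over $\mathfrak p$ and has dimension $d$. So it is minimal over $(\mathcal I)$, which has convergent generators by Step 3. This time $G$ in (4.4) is convergent. Hence the $\varphi(t_i)$ converge, locally uniformly for $\tau$ outside a hypersurface, on every branch of $\mathbb K$.

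Choose a small closed polydisc with rational centre and radius on which this holds, and on which $\mathbb K$ is unramified and the elements of $E$ are holomorphic. Let $\mathcal T$ be the product of this polydisc with the set of all branches, with the uniform measure. By Step 3, for every $x\in\mathcal G$ the series $\varphi(x)$ converges uniformly on $\mathcal T$ for small $s$. So there is a rational $\varrho>0$ such that, after replacing $s$ by $\varrho s$, the bounds $|c_j(x)|\le10^{-j}$ hold for all $j$ on a set of $x$ of positive measure.

Put $F_j=\varrho^jE_j$. We check (1.5). Choose a nonzero $Q\in\mathbb Z[\tau]$ such that $QE$ is integral over $\mathbb Z[\tau]$. For $c\in E_j$, the characteristic polynomial of $Q^jc$ has coefficients in $\mathbb Z[\tau]$ of degree $O(j)$.

A nonzero integer polynomial of degree $O(j)$ has mean logarithm at least $-Cj$ on the polydisc. Applied to the norm of $Q^jc$, this gives the first part of (1.5). A bound for $c$ on $\mathcal T$ bounds the integer coefficients of the characteristic polynomial by $e^{C(j+a+1)}$. This gives the second part.

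For fixed $J$, the truncation of $\varphi$ takes finitely many values on our set of positive measure. It is therefore internal on an internal subset of half that measure. There (1.6) holds by the enlargement of $\mathcal I$, and (1.7) holds by (4.3). Thus $\pi$ has charts of every order, with one model and one constant $q'$.

Finally, give the site $\pi_i$ the weight $\log\pi_i/h$. Since $h\to\infty$ and the sites are coprime, almost every site is infinite. Only countably many models arise above. For a given model and integer $q'$, the sites with charts of every order form a countable intersection of internal sets. One of these countably many intersections has positive Loeb measure. Łoś's theorem now gives Proposition 3. ∎

## Section 5. Proof of Proposition 1, Part III: The contradiction

We prove Proposition 4. Assume the configuration exists. Constants $c,C$ depend only on the model and $q$, while $C_m$ may also depend on a parameter $m$. We choose $J$ after all other parameters and then let $r$ be large.

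**Step 1.** *Normalization.*

Put $\alpha_i=\log\pi_i/h$ and $w_p=\sigma_p\log p/h$. Keep only the $\lceil r/2q\rceil$ largest $\pi_i$, which we continue to call sites.

With probability at least $c$, two things hold: the sites whose chart contains $X$ have total weight at least $c$, and $\sum w_p(v_p(X)/\sigma_p)^2\le C$. Fix the most popular such set of sites and discard the other sites. By (1.4), we obtain a set $\mathcal X$ contained in all the remaining charts, with
$$|\mathcal X|\ge e^{cr},\qquad c\le\sum\alpha_i\le C,\qquad\sum_pw_p\frac{v_p(x)^2}{\sigma_p^2}\le C\quad(x\in\mathcal X).$$
In particular $x\le e^{Ch}$ on $\mathcal X$, and $h\ge cr$. By (1.7), distinct $x,x'\in\mathcal X$ satisfy
$$\sum_i\alpha_i\min\big(J,\operatorname{ord}_s(\varphi_i(x)-\varphi_i(x'))\big)\le C.\tag{5.1}$$

This has two consequences. First, there is a constant $J_0$ such that the truncations $\psi_i$ of $\varphi_i$ at degree $J_0$ distinguish any two points of $\mathcal X$ on a set of sites of weight at least $c$. Each $\psi_i$ takes at most $C$ values, by (1.5).

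Second, for any fixed $m$ we may assume that all $\alpha_i\le1/m$. Otherwise a truncation of some $\varphi_i$ at degree $Cm$ would be injective on $\mathcal X$, which is impossible for large $r$.

By (1.5) there is $0<\rho<1$ such that $\int_{\mathcal T}|b|\ge4\rho$ for all nonzero $b\in F_l$ with $l\le J_0$.

We introduce a space of *places* $v$ with a finite measure $\gamma$. Let $C_1$ be a large constant, fixed in Step 3.

- The *arithmetic places* are $\infty$, of mass $C_1$, and the primes $p$ with $\sigma_p>0$ that divide no $\pi_i$, of mass $C_1w_p$. Put $\ell_\infty(y)=h^{-1}\log|y|$ and $\ell_p(y)=-v_p(y)/\sigma_p$.
- The *analytic places* are the triples $(i,\tau,s)$ with $\tau\in\mathcal T$ and $|s|\in\{1,\rho\}$. For each $i$, the outer part $|s|=1$ and the inner part $|s|=\rho$ both carry $\alpha_i$ times the product probability measure. Put $\ell_v(x)=\log|\varphi_i(x)(\tau,s)|$ for $x\in\mathcal X$.

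For $x,x'\in\mathcal X$, the product formula and the mean value property give $\int(\ell_v(x)-\ell_v(x'))\,d\gamma=0$. Also $\int\ell_v(x)^2d\gamma\le C$, and $|\ell_v(x)|\le|s|/8$ at the analytic places.

For a product $Y=\prod_{a=1}^mx_a/x_a'$ of elements of $\mathcal X$, define its *profile*
$$u(v)=\frac1m\sum_a\big(\ell_v(x_a)-\ell_v(x'_a)\big).$$

**Step 2.** *Let $\omega$ be the reciprocal of a large integer, and let $m=\omega^{-4/\omega^2}$. There are $\delta\in[1/m,\omega]$, products $Y_1,\dots,Y_m$ with profiles $u_j$, and disjoint sets of sites $S_j$, with the following two properties.*

*(i) For $i\in S_j$, the average of $\max(0,-u_j)$ over the outer places of $i$ is at least $\rho$.*

*(ii) The indices split into $1/\delta$ blocks of length $\delta m$, and at least $c/\delta$ of the blocks $\mathcal B$ satisfy*
$$\sum_{j\in\mathcal B}\sum_{i\in S_j}\alpha_i\ge c\delta,\qquad\int\max_{j\in\mathcal B}|u_j|\,d\gamma\le C\omega\sqrt\delta.\tag{5.2}$$

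Form $2m$ disjoint random sets of sites $P_1,\dots,P_m,T_1,\dots,T_m$. Each site independently joins any given one of them with probability $c_2/m$, where $c_2$ is a small constant.

Choose $l$ uniformly from $\{0,\dots,m-1\}$. Partition $\mathcal X$ by the values of $\psi_i$ for $i\in P_1\cup\dots\cup P_l$, and choose a cell with probability proportional to its size. For each $j$, choose $X_j,X'_j$ independently and uniformly in this cell. Refine the cell by the $\psi_i$ with $i\in T_j$. Let $Y_j$ be the product of $m$ independent uniform elements of the subcell of $X_j$, divided by the corresponding product for $X'_j$. Put
$$S_j=\{i\in T_j:\psi_i(X_j)\ne\psi_i(X_j')\}.$$

For $i\in S_j$, the profile $u_j$ is the real part of a holomorphic function of $s$ vanishing at $0$. Its first nonzero coefficient is that of $\psi_i(X_j)-\psi_i(X'_j)$. Cauchy's formula and the choice of $\rho$ give (i).

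If $c_2$ is small, the number of cells is at most $|\mathcal X|^{1/2}$ with probability at least $3/4$. So $X_j\ne X'_j$ with probability at least $1/2$. By Step 1, the expected weight of $S_j$ is at least $c/m$.

Let $F$ be any function on $\mathcal X$. Its conditional expectations given the partitions defined by $P_1\cup\dots\cup P_l$ form a martingale in $l$. The squared increments have total expectation at most $\operatorname{Var}F$. Refining by $T_j$ has the same distribution as refining by $P_{l+1}$. Averaging over $l$ and adding the sampling variance, we obtain
$$\mathbb E\int u_j^2\,d\gamma\le\frac4m\int\operatorname{Var}\ell_v\,d\gamma\le\frac Cm.\tag{5.3}$$

The intervals $\mathcal J_\delta=(\omega\sqrt\delta,\sqrt\delta/\omega]$, for $\delta=\omega^{4n}$ and $1\le n\le\omega^{-2}$, are disjoint. The $u_j$ are identically distributed. So for one such $\delta$, the range $|u_j|\in\mathcal J_\delta$ contributes at most $C\omega^2/m$ to (5.3). Now
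$$\max_{j\in\mathcal B}|u_j|\le\omega\sqrt\delta+\sum_{j\in\mathcal B}u_j^2\Big(\frac{1_{\mathcal J_\delta}(|u_j|)}{\omega\sqrt\delta}+\frac\omega{\sqrt\delta}\Big).$$
Hence the integral in (5.2) has expectation at most $C\omega\sqrt\delta$.

The weight in (5.2) has mean at least $c\delta$. Its second moment is at most $C\delta^2$, since $S_j\subset T_j$ and $\alpha_i\le1/m\le\delta$. By the inequalities of Paley–Zygmund and Markov, each block satisfies (5.2) with probability at least $c$. This proves (ii).

**Step 3.** *An extremal set.*

Fix $x_*\in\mathcal X$. Let $R_k$ be the set of sums of at most $2^k$ terms, each of which is $\pm$ a product of at most $k$ numbers from
$$\{x/x_*:x\in\mathcal X\}\cup\{Y_j^{\pm1}:j\le m\}.$$
We consider only $1\le k\le k_1$, where $k_1$ is chosen below and $J$ is large in terms of $k_1$ and $m$.

In an expression for $g\in R_k$, substitute $\varphi_i(x)$ for each $x$. The resulting series has its $j$th coefficient in $F_j$ and is bounded by $e^{C_mk}$ on $|s|\le2$. By (1.6), its truncation $g_i$ at degree $J$ depends only on the number $g$. Put $\ell_v(g)=\log|g_i(\tau,s)|$ at the analytic places. The truncation error on $|s|\le1$ is at most $e^{C_mk}2^{-J}$.

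Elements of $R_{k+1}$ have numerators at most $e^{C_mkh}$ and denominators prime to all $\pi_i$. So by (1.7), $g\in R_k$ is determined by the first $C_mk$ coefficients of the $g_i$. By (1.5),
$$\log|R_k|\le r(C_mk)^{n_0},\tag{5.4}$$
where $n_0$ depends only on the model.

Let $\Delta$ be a bounded measurable function on the places, with $\Delta\ge-mk$ at the analytic places. For a small $\eta>0$, put
$$\mathcal L(k,\Delta)=\{g\in R_k:\ell_v(g)\le\Delta(v)\text{ for all }v\},$$
$$V(k,\Delta)=\log|\mathcal L(k,\Delta)|,\qquad\Lambda(k,\Delta)=\int\Delta\,d\gamma+\eta k.$$
Write $\Delta_i^{\rm out}$ and $\Delta_i^{\rm in}$ for the averages of $\Delta$ over the outer and inner places of $i$.

Suppose $0\ne g\in\mathcal L(k,\Delta)$. Jensen's formula and (1.5) show that both averages are at least $-C\min(J,\operatorname{ord}_sg_i)$. If $g_i=0$, this follows instead from $\Delta\ge-mk\ge-J$. By (1.7), we may fix $C_1$ so that both averages are at least $-\frac12C_1v_{\pi_i}(g)$.

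By the product formula, the arithmetic places contribute at least $C_1\sum\alpha_iv_{\pi_i}(g)$ to $\int\Delta\,d\gamma$. Therefore
$$\int\Delta\,d\gamma\ge\sum_i\alpha_i\big|\Delta_i^{\rm out}-\Delta_i^{\rm in}\big|\ge0.\tag{5.5}$$

For $T\ge1$, let
$$G(T)=\max\{\log V-\Lambda/T:\ k\le k_1,\ V>0\}.$$
The maximum exists because $R_{k_1}$ is finite. Using the set $\mathcal X/x_*$ for the lower bound, and (5.4) and (5.5) for the upper bound, we get
$$\log r-C\le G(T)\le\log r+n_0\log T+C_{m,\eta}.$$
Hence, given $T_0$, there is $T\ge T_0$ with $G(2T)-G(T)\le n_0$, and $T$ is bounded in terms of $T_0,m,\eta$.

Let $(k,\Delta)$ attain $G(T)$, with values $V_*,\Lambda_*$. Since $G(2T)\ge G(T)+\Lambda_*/2T$, we have
$$\Lambda_*\le2n_0T.\tag{5.6}$$
Every admissible pair satisfies
$$V\le V_*\,e^{(\Lambda-\Lambda_*)/T}.\tag{5.7}$$
By (5.5) and (5.6), $k\le2n_0T/\eta$. So $k_1$ may be fixed in advance, large enough that all pairs used below are admissible.

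**Step 4.** *Intersecting the dilates.*

The sets $S_j$ are disjoint. By (5.5) and (5.6), one of the blocks satisfying (5.2) also satisfies
$$\sum_{i\in S}\alpha_i\big|\Delta_i^{\rm out}-\Delta_i^{\rm in}\big|\le C\delta T,\qquad S=\bigcup_{j\in\mathcal B}S_j.\tag{5.8}$$
Number its indices $1,\dots,b$.

Let $L$ be a large constant. Put $n=\lceil LT/m\rceil$ and $a=nm$, so that $LT\le a\le2LT$ if $T_0\ge m$. Define
$$\Delta_j=\Delta+a\min(0,u_1,\dots,u_j),\qquad z_j=\frac1T\int(\Delta_{j-1}-\Delta_j)\,d\gamma\ge0,$$
with $\Delta_0=\Delta$. Put $z=\sum z_j$. By (5.2),
$$z\le CL\omega\sqrt\delta.\tag{5.9}$$
We estimate $V_j=V(k+n+j,\Delta_j+j+1)$ at $j=b$ in two ways. The shifts in $k$ and the added constants change $\Lambda/T$ by at most
$$\epsilon=2L\eta+Cm/T_0.$$

*Lower bound.* The truncation error is negligible, so
$$Y_j^n\,\mathcal L(k,\Delta)\subset\mathcal L(k+n,\Delta+au_j+1).$$
For finite sets $\mathcal U,\mathcal U'\subset\mathbb Q$ we have
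$$|\mathcal U+\mathcal U'|\cdot|(\mathcal U-\mathcal U)\cap(\mathcal U'-\mathcal U')|\ge|\mathcal U|\,|\mathcal U'|.$$
Apply this to the dilate above and to the set counted by $V_{j-1}$. We obtain
$$V_j\ge V_{j-1}+V_*-V\big(k+n+j,\ \max(\Delta_{j-1},\Delta+au_j)+j+1\big).$$
Since $\int u_j\,d\gamma=0$, the maximum has integral $\int\Delta\,d\gamma+Tz_j$. By (5.7), the last term is at most $V_*e^{z_j+\epsilon}$. Summing over $j$ and using $V_0\ge V_*$,
$$V_b\ge V_*\Big(1-\sum_j(e^{z_j+\epsilon}-1)\Big)\ge V_*\big(2-e^{z+m\epsilon}\big).\tag{5.10}$$

*Upper bound.* For $i\in S$, replace the values of $\Delta_b$ at the inner places by the Poisson integral of its values at the outer places. Since $\log|g_i|$ is subharmonic in $s$, no element of the set counted by $V_b$ is lost.

The replacement changes $\int\Delta_b\,d\gamma$ by $\sum_{i\in S}\alpha_i\big((\Delta_b)_i^{\rm out}-(\Delta_b)_i^{\rm in}\big)$. All profiles are at most $\rho/4$ in absolute value at the inner places. By property (i), (5.2) and (5.8), the change is at most
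$$\sum_{i\in S}\alpha_i\Big(\Delta_i^{\rm out}-\Delta_i^{\rm in}-a\rho+\frac{a\rho}4\Big)\le C\delta T-cL\delta T.$$
Fix $L$ so that this is at most $-\delta T$. This choice does not depend on $\omega$. By (5.7),
$$V_b\le V_*\,e^{-z-\delta+\epsilon}.\tag{5.11}$$

Combining (5.10) and (5.11) gives
$$e^{z+m\epsilon}+e^{-z-\delta+\epsilon}\ge2.\tag{5.12}$$
Choose $\omega$ so small that (5.9) gives $z^2\le\delta/10$, and hence $e^z+e^{-z-\delta}\le2-\delta/2$. This fixes $m$, and $\delta\ge1/m$. Now take $\eta$ small and $T_0$ large in terms of $m$. Then (5.12) is false.

This proves Proposition 4, and with it Proposition 1 and the Theorem. ∎

## Section 6. Remarks

(1) In the formulation of [B-C], one may take $k(b)=2b$ for all sufficiently large sets. The value obtained there was $C^{b^4}$. Because we use compactness, the argument gives no value for $N_0$.

(2) The integers are used in Step 4 of Section 4. Almost all of the height sits at unbounded prime powers, so the limiting local rings have characteristic zero. There is no counterpart of this for the algebraic numbers of large degree and bounded height in [B-S-S-Z].

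(3) To obtain stability for both operations at once, we need the two increments in (1.3) to have sum less than $H(X)$. A counterexample to the Erdős–Szemerédi conjecture would only make each of them less than $H(X)$. This accounts for the remaining factor $2$ in (1.2).
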